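\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{oss}{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\rn{\mathbb{R}^n}
\def\E{\mathbb{E}}
\def\M{\mathcal{M}}
\def\D{\mathcal{D}}
\def\HH{\mathbb{H}}
\def\eps{\varepsilon}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\dist}{dist}

\title[Sharp stability for torsional rigidity]{Sharp stability of the Brunn-Minkowski inequality for torsional rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Borell's Brunn-Minkowski inequality for torsional rigidity is stable with optimal exponents, for arbitrary bounded open sets and with constants depending only on the dimension and on the weight. The deficit controls the square of the relative asymmetry of the two sets, and it controls linearly the torsional rigidity gained by passing to convex hulls. No estimate by a fixed power of the asymmetry holds for the first Dirichlet eigenvalue.
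\end{abstract}
\maketitle

\section{Introduction}

In this paper $n\ge2$, $\lambda\in(0,1)$, and $\Omega_0,\Omega_1$ are non-empty bounded open subsets of $\rn$. They need not be convex, connected or regular. We write
$$
\Omega_\lambda=(1-\lambda)\Omega_0+\lambda\Omega_1 .
$$
The torsion function $u_\Omega\in H^1_0(\Omega)$ of a bounded open set $\Omega$ is the solution of $\Delta u=-2$, extended by zero, and the \emph{torsional rigidity} is $\tau(\Omega)=\int u_\Omega$. Our subject is the stability of the following inequality.

\begin{thm}[Borell's inequality]\label{borell}
$$
\tau(\Omega_\lambda)^{\frac1{n+2}}\ge(1-\lambda)\,\tau(\Omega_0)^{\frac1{n+2}}+\lambda\,\tau(\Omega_1)^{\frac1{n+2}} .
$$
\end{thm}

It is due to Borell \cite{Bo}, and Colesanti \cite{Co} showed that among convex sets only homothetic pairs give equality. Ghilli and Salani \cite{GS} made this quantitative in terms of the \emph{relative asymmetry}
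$$
A(\Omega_0,\Omega_1)=\inf_{x\in\rn}\frac{|\Omega_0\,\triangle\,(x+t\Omega_1)|}{|\Omega_0|},
\qquad t^n=\frac{|\Omega_0|}{|\Omega_1|},
$$
and of the Hausdorff distance $H_0$ between homothetic copies with unit volume and a common centroid. For convex sets they bounded the deficit from below by multiples of $A^6$ and of $H_0^{3(n+1)}$. This question was their motivation for studying the stability of the Borell-Brascamp-Lieb inequality. Related estimates are in \cite{BF}.

For the volume, the stability problem has since been solved. Figalli, Maggi and Pratelli \cite{FMP} had obtained the optimal power $A^2$ for convex sets. Figalli, van Hintum and Tiba \cite{FHT1} obtained it for all measurable sets, together with a linear bound on the convex hulls. On the functional side, Rossi and Salani \cite{RS} gave stability estimates without the concavity assumption of \cite{GS}, and the sharp $L^1$ stability of the Borell-Brascamp-Lieb inequality was proved in \cite{FHT2} (see also \cite{MR}).

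These results do not settle the question for $\tau$. They bound $\|u_{\Omega_0}-u_{\Omega_1}\|_{L^1}$ by the square root of the deficit, but torsion functions vanish on the boundary, quadratically at a sharp edge, and a power is lost in passing from the functions to their supports. To our knowledge the optimal exponent was unknown even for convex sets in the plane. We determine it for all open sets.

\begin{thm}\label{thmA}
If $\tau(\Omega_0)=\tau(\Omega_1)$, then
\begin{equation}\label{eqA}
\tau(\Omega_\lambda)\ge\tau(\Omega_0)\left(1+c\,A(\Omega_0,\Omega_1)^2\right),
\end{equation}
where $c>0$ depends only on $n$ and $\lambda$. If the two sets are convex, one can take $c=c_n\lambda(1-\lambda)$, with $c_n>0$ depending only on $n$.
\end{thm}

We also find the optimal exponent for the Hausdorff distance. Here $\co$ denotes the convex hull.

\begin{thm}\label{thmH}
Let $K_i=\co\Omega_i$ and $\tilde d=\max_{i=0,1}\operatorname{diam}(K_i)/|K_i|^{1/n}$. If $\tau(\Omega_0)=\tau(\Omega_1)$, then
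$$
\tau(\Omega_\lambda)\ge\tau(\Omega_0)\left(1+c\,\big(H_0(K_0,K_1)/\tilde d\,\big)^{n+2}\right),
$$
with $c$ as in Theorem \ref{thmA}.
\end{thm}

Both theorems come from our main result, which is the counterpart for torsional rigidity of the two theorems of \cite{FHT1}.

\begin{thm}\label{main}
There are $\delta_0,C>0$, depending only on $n$ and $\lambda$, with the following property. Assume that
\begin{equation}\label{hyp}
\tau(\Omega_0)=\tau(\Omega_1),\qquad\tau(\Omega_\lambda)\le(1+\delta)\,\tau(\Omega_0),
\end{equation}
with $0\le\delta\le\delta_0$. Then:
\begin{enumerate}
\item[(i)] $\tau(\co\Omega_i)\le(1+C\delta)\,\tau(\Omega_i)$ for $i=0,1,\lambda$;
\item[(ii)] after a translation of $\Omega_1$, the convex set $K=\co(\Omega_0\cup\Omega_1)$ satisfies
$$
|K\setminus\Omega_0|+|K\setminus\Omega_1|\le C\sqrt\delta\,|K|;
$$
\item[(iii)] each of $\co\Omega_0$, $\co\Omega_1$ contains a homothetic copy of the other with ratio $1-C\delta^{1/(n+2)}$.
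\end{enumerate}
\end{thm}

\begin{oss}
The condition $\tau(\Omega_0)=\tau(\Omega_1)$ is a normalization. In general one puts $t_i=\tau(\Omega_i)^{1/(n+2)}$ and applies the theorems to the sets $\Omega_i/t_i$, with weight $\lambda t_1/((1-\lambda)t_0+\lambda t_1)$.
\end{oss}

\begin{oss}
All the exponents above are optimal, and so is the factor $\lambda(1-\lambda)$ in Theorem \ref{thmA}; see \S\ref{examples}. We do not determine the optimal dependence on $n$, nor the optimal dependence on $\lambda$ for non-convex sets.
\end{oss}

\begin{oss}
Torsional rigidity is a borderline case. Removing a set of volume $v$ at an acute edge can change $\tau$ by as little as $v^2$, which is exactly what (ii) allows. In particular the torsional deficit does not control the volume deficit linearly, and $|\co\Omega_0\setminus\Omega_0|$ can have order $\sqrt\delta$ even when $\Omega_0=\Omega_1$. The first Dirichlet eigenvalue is still less sensitive to corners, and for it the analogue of \eqref{eqA} fails with every exponent.
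\end{oss}

The proof writes $\tau(\Omega)$ as an average, over the shape $\omega$ of a Brownian path, of the measure $X_\omega(\Omega)$ of the set of homothetic copies of $\omega$ contained in $\Omega$. Path integrals have been used for inequalities of this type since \cite{BL}; see \cite{Bo2} and, recently, \cite{LLS}. Each $X_\omega$ is a volume in $\R^{n+2}$, and it satisfies a Brunn-Minkowski inequality whose stability can be studied uniformly in $\omega$. Two obstacles remain.

First, Brunn-Minkowski inequalities are not preserved by averaging: a variance term appears with the wrong sign. We control it by an energy estimate which compares two convex sets with their intersection and with the convex hull of their union (Proposition \ref{convex}).

Second, the convex hull of the set of paths in $\Omega$ is in general smaller than the set of paths in $\co\Omega$. We close this gap by combining Ball's convexity theorem with a second moment estimate (Lemma \ref{paths}).

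In \S2 we collect known facts. In \S3 we prove Theorem \ref{borell} for open sets and extract a rough stability estimate from the proof. Two estimates on the classical Brunn-Minkowski inequality are proved in \S4. Convex sets are treated in \S5 and convex hulls in \S6. Theorem \ref{main} is proved in \S7, and Theorems \ref{thmA} and \ref{thmH} in \S8. Applications and examples are in \S9.

\section{Notation and preliminaries}

We put $N=n+2$. The notation $a\lesssim b$ means $a\le Cb$, where $C$ depends only on the dimension and on $\lambda$ (and on $R$ in Lemma \ref{gain}). These constants never depend on the auxiliary parameters $\eps$ and $\sigma$. We write $a\approx b$ if $a\lesssim b\lesssim a$. The closed ball of radius $R$ about the origin is $B_R$, and $|\cdot|$ is Lebesgue measure, or length for subsets of a line.

\subsection{Means}
For $a,b>0$ let $\M_q(a,b)=((1-\lambda)a^q+\lambda b^q)^{1/q}$ and $\M_0(a,b)=a^{1-\lambda}b^\lambda$. Fix $p<q$. The quotient $\M_q/\M_p\ge1$ is close to $1$ only if $a/b$ is. As long as $a\approx b$,
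\begin{equation}\label{means}
\M_q(a,b)-\M_p(a,b)\approx(a-b)^2/a .
\end{equation}

\subsection{Convex bodies}\label{bodies}
The following facts are in \cite[Chapter 7]{Sch}. For convex bodies $K,W\subset\rn$ let $K\ominus sW=\{x:x+sW\subset K\}$, and let $r=r(K,W)$ be the largest $s$ for which this set is non-empty. For $0\le s\le r$ it contains a translate of $(1-s/r)K$. With $V$ the mixed volume, put $P_K(s)=nV(K\ominus sW,\dots,K\ominus sW,W)$. Then
\begin{equation}\label{inner}
|K\ominus sW|=\int_s^rP_K(t)\,dt .
\end{equation}
The function $K\mapsto V(K,\dots,K,W)^{1/(n-1)}$ is monotone, and concave under Minkowski combinations. Hence $P_K(s)^{1/(n-1)}$ is non-decreasing in $K$, non-increasing in $s$, and jointly concave in $(K,s)$.

For convex bodies $K,L\subset\R^k$ and $V_1=V(K,\dots,K,L)$, Diskant's inequality is
\begin{equation}\label{diskant}
\left(V_1^{\frac1{k-1}}-r(K,L)\,|L|^{\frac1{k-1}}\right)^k\le V_1^{\frac k{k-1}}-|K|\,|L|^{\frac1{k-1}} .
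\end{equation}

We also need Ball's extension of Busemann's theorem \cite{Ba}, \cite[\S2.5]{BGVV}.

\begin{prop}\label{ball}
If $f:\R^2\to[0,\infty)$ is log-concave, has compact support and $f(0)>0$, then $z\mapsto\left(\int_0^\infty sf(sz)\,ds\right)^{-1/2}\in[0,\infty]$ is convex.
\end{prop}

\subsection{Stability of the Brunn-Minkowski inequality}
The next statement is contained in \cite[Theorems 1.3 and 1.4]{FHT1}.

\begin{prop}\label{fht}
Let $S_0,S_1\subset\R^k$ be measurable, with $|S_0|=|S_1|\in(0,\infty)$ and $|(1-\lambda)S_0+\lambda S_1|\le(1+\delta)|S_0|$. If $\delta$ is small enough in terms of $k$ and $\lambda$, then $|\co S_i\setminus S_i|\lesssim\delta|S_0|$ for $i=0,1$. Moreover, after a translation of $S_1$, there is a convex set $C\supset S_0\cup S_1$ with $|C\setminus S_i|\lesssim\sqrt\delta\,|S_0|$.
\end{prop}

\subsection{The torsion function}
Let $J(v)=\int(2v-\frac12|Dv|^2)$. Then $J(u_\Omega)=\tau(\Omega)$ and
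\begin{equation}\label{energy}
\tau(\Omega)-J(v)=\frac12\int|D(u_\Omega-v)|^2\qquad\text{for }v\in H^1_0(\Omega).
\end{equation}
The function $u_\Omega$ increases with $\Omega$ and is continuous along increasing unions. If $K$ is convex with inradius $r$, then
\begin{equation}\label{convexbounds}
u_K\lesssim r^2,\qquad|Du_K|\lesssim r,\qquad\tau(K)\approx r^2|K| .
\end{equation}
Indeed, $K$ lies in a slab of width $\lesssim r$, which gives the first bound. Let $d_K=\dist(\cdot,\partial K)$. The barrier $Cr\ell-\ell^2$ on $K\cap\{\ell<r\}$, where $\ell$ is the distance from a support hyperplane, gives $u_K\lesssim rd_K$, and the interior gradient estimate gives the second bound. The third follows from the first and from $u_K\ge d_K^2/n$.

\subsection{Brownian paths}\label{brown}
Let $\omega:[0,1]\to\rn$ be a standard Brownian path starting at $0$, with law $\mathbb P$ and expectation $\E$. Almost surely $\co\omega([0,1])$ is a convex body, and we consider only such $\omega$. On $\HH=\rn\times(0,\infty)$ let $d\mu=2s\,dx\,ds$, and set
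$$
\Gamma_\omega(\Omega)=\{(x,s)\in\HH:\ x+s\,\omega([0,1])\subset\Omega\},\qquad X_\omega(\Omega)=\mu(\Gamma_\omega(\Omega)).
$$
We often omit the subscript $\omega$. Since $u_\Omega(x)$ is the expected exit time from $\Omega$ of Brownian motion started at $x$, Brownian scaling gives
\begin{equation}\label{repr}
\tau(\Omega)=\E\,X(\Omega).
\end{equation}
The set $\Gamma(\Omega)$ is open and bounded, its closure contains $\Omega\times\{0\}$, and it is convex if $\Omega$ is. The functional $X$ is monotone and homogeneous of degree $N$, and
\begin{equation}\label{super}
(1-\lambda)\Gamma(\Omega_0)+\lambda\Gamma(\Omega_1)\subset\Gamma(\Omega_\lambda).
\end{equation}
To $S\subset\HH$ we associate the set
\begin{equation}\label{lift}
\{(x,y)\in\rn\times(0,\infty)^2:\ (x,y_1+y_2)\in S\}\subset\R^N,
\end{equation}
whose volume is $\mu(S)/2$. This operation commutes with Minkowski combinations and with convex hulls: given a decomposition of $(x,s)$ into points $(x_j,s_j)$, decompose $(x,y)$ into the points $(x_j,s_jy/s)$. So we may treat $\mu$ as a volume in $\R^N$.

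\section{A proof of Theorem \ref{borell}}

We include a proof because we need it without convexity. It is a form of the concavity maximum principle of Korevaar and Kennington; compare \cite{Co}. Write $u_i=u_{\Omega_i}$.

\begin{proof}
We claim that, for $x_0\in\Omega_0$, $x_1\in\Omega_1$ and $x_\lambda=(1-\lambda)x_0+\lambda x_1$,
\begin{equation}\label{pointwise}
\sqrt{u_\lambda(x_\lambda)}\ge(1-\lambda)\sqrt{u_0(x_0)}+\lambda\sqrt{u_1(x_1)} .
\end{equation}
Take smooth open sets $\Omega_i'\Subset\Omega_i$, and put $w_i=\sqrt{u_{\Omega_i'}}$ for $i=0,1$ and $w_\lambda=\sqrt{u_\lambda}$. Consider a maximum point in $\overline{\Omega_0'}\times\overline{\Omega_1'}$ of $\bar w-w_\lambda(x_\lambda)$, where $\bar w=(1-\lambda)w_0(x_0)+\lambda w_1(x_1)$. The function $w_\lambda$ is smooth and positive near $x_\lambda$, while by Hopf's lemma $w_0$ and $w_1$ have infinite inward slope on the boundary. So the maximum is interior, and the three gradients have a common value $p$.

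Move $x_i$ along $x_i+t\,w_i(x_i)e_j$ for $i=0,1$, and sum the second derivatives at $t=0$ over $j$. Since $w_i\Delta w_i=-(1+|p|^2)$ for $i=0,1,\lambda$, we get
$$
0\ge(1-\lambda)w_0^2\Delta w_0+\lambda w_1^2\Delta w_1-\bar w^2\Delta w_\lambda=(1+|p|^2)\,\bar w\left(\frac{\bar w}{w_\lambda}-1\right).
$$
Thus the maximum is non-positive, and \eqref{pointwise} follows as $\Omega_i'\uparrow\Omega_i$.

Now let $\widehat\Omega=\{(x,y)\in\Omega\times\R^2:|y|^2<u_\Omega(x)\}$. Then
\begin{equation}\label{hat}
|\widehat\Omega|=\pi\tau(\Omega),\qquad(1-\lambda)\widehat\Omega_0+\lambda\widehat\Omega_1\subset\widehat\Omega_\lambda,
\end{equation}
and the Brunn-Minkowski inequality in $\R^N$ concludes the proof.
\end{proof}

By \eqref{hat}, $\widehat\Omega$ is convex when $\Omega$ is. Applying a stability theorem to these sets of revolution is the method of \cite{RS}. It gives the following starting point.

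\begin{lem}\label{rough}
Let $0<\eps<1/2$. Assume \eqref{hyp} with $\tau(\Omega_0)=1$ and with $\delta$ small enough in terms of $n,\lambda,\eps$. After translating the two sets,
\begin{equation}\label{L1}
\|u_0-u_1\|_{L^1}\lesssim\sqrt\delta,
\end{equation}
and there is a bounded open convex set $Q\ni0$ such that
$$
\Omega_0\cup\Omega_1\subset Q,\qquad(1-\eps)Q\subset\Omega_\lambda\cap\co\Omega_0\cap\co\Omega_1 .
$$
\end{lem}

\begin{proof}
By \eqref{hat} and Proposition \ref{fht}, after translating $\Omega_1$ there are $y_0\in\R^2$ and an open convex set $C$ which contains $\widehat\Omega_0$ and $\widehat\Omega_1+(0,y_0)$ and exceeds each of them by a volume $\lesssim\sqrt\delta$. Comparing the areas of the sections over $x\in\rn$ gives \eqref{L1}.

Let $Q$ be the projection of $C$ on $\rn$ and $\phi(x)$ the area of the section of $C$ over $x$. Then $\int_{Q\setminus\Omega_i}\phi\lesssim\sqrt\delta$, and $\phi(x_*)\ge1/|Q|$ for some $x_*\in Q$. As $\sqrt\phi$ is concave, $\phi\ge t^2/|Q|$ on $tx_*+(1-t)Q$. Hence $|Q\setminus\Omega_i|\lesssim(t+t^{-2}\sqrt\delta)|Q|$ for $0<t<1$, and so $|Q\setminus\Omega_i|\lesssim\delta^{1/6}|Q|$.

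Move the origin to the centroid of $Q$, so that $-Q/n\subset Q$. Let $z\in(1-\eps)Q$. For $v\in(\eps/n)Q$ the points $z+\lambda v$ and $z-(1-\lambda)v$ lie in $Q$. If $\delta$ is small, we can choose $v$ so that the first is in $\Omega_0$ and the second in $\Omega_1$, and then $z\in\Omega_\lambda$. Choosing both points in $\Omega_i$ shows that $z\in\co\Omega_i$.
\end{proof}

\section{Two estimates for the classical Brunn-Minkowski inequality}

Let $K_0,K_1\subset\R^k$ be convex bodies, $k\ge2$, with
\begin{equation}\label{position}
B_1\subset K_i\subset B_R\quad\text{and the same centroid}.
\end{equation}
Put $K_\lambda=(1-\lambda)K_0+\lambda K_1$. Given a unit vector $e$, for $y\in e^\perp$ with $|y|<1/2$ let
$$
f_i(y)=\max\{t:y+te\in K_i\}\quad(i=0,1,\lambda),\qquad g=f_\lambda-(1-\lambda)f_0-\lambda f_1\ge0 .
$$

\begin{lem}\label{gain}
Let $\D=|K_\lambda|-|K_0|^{1-\lambda}|K_1|^\lambda$. For every $e$ we have $\int_{|y|<1/4}g\,dy\lesssim\D$.
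\end{lem}

\begin{proof}
\emph{Step 1.} We use Brenier's map, as in \cite{FMP}, in Minty's parametrization. There is a convex function $\varphi:\R^k\to\R$ whose gradient carries the uniform probability on $K_0$ to that on $K_1$. On a Borel set $K'\subset K_0$ of full measure, $D\varphi$ exists, is injective and takes values in $K_1$ (see \cite[Chapter 2]{Vi}).

Let $a_0$ be the gradient of the Legendre transform of $(1-\lambda)|x|^2/2+\lambda\varphi(x)$, and define $a_1$ by $z=(1-\lambda)a_0(z)+\lambda a_1(z)$. These are Lipschitz maps on $\R^k$, and $a_1(z)\in\partial\varphi(a_0(z))$. Almost everywhere $Da_0$ and $Da_1$ are commuting symmetric matrices, with eigenvalues $\alpha_j,\beta_j\ge0$ such that $(1-\lambda)\alpha_j+\lambda\beta_j=1$. Put $v=a_0-a_1$, so that $|Dv|\lesssim1$.

On $Z=a_0^{-1}(K')$ we have $a_1=D\varphi\circ a_0$. Hence $Z\subset K_\lambda$, and $a_i$ maps $Z$ injectively onto a subset of full measure of $K_i$. By the area formula,
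$$
\rho:=\frac{\det Da_0}{|K_0|}=\frac{\det Da_1}{|K_1|}\quad\text{a.e. on }Z,\qquad\int_Z\rho=1,\qquad\int_Zv\rho=0,
$$
the last because the centroids agree. Since $\alpha_j^{1-\lambda}\beta_j^\lambda\le1-c(\alpha_j-\beta_j)^2$ for some $c=c(\lambda)>0$,
$$
|K_0|^{1-\lambda}|K_1|^\lambda=\int_Z\prod_j\alpha_j^{1-\lambda}\beta_j^\lambda\le|Z|-c'\int_Z|Dv|^2 .
$$
So $|K_\lambda\setminus Z|\le\D$ and $\int_{K_\lambda}|Dv|^2\lesssim\D$. As $\rho\lesssim1$, Poincar\'e's inequality on the convex set $K_\lambda$ gives $\int_{K_\lambda}|v|^2\lesssim\D$.

\emph{Step 2.} We show that, for every $e$,
\begin{equation}\label{L2}
\int_{|y|<1/2}(f_\lambda-f_i)^2\,dy\lesssim\D,\qquad i=0,1 .
\end{equation}
The segment $K_\lambda\cap(y+\R e)$ has length between $1$ and $2R$. Let $\ell(y)$ be the length of its part outside $Z$, and $v^*(y)$ the maximum of $|v|$ on it. By Step 1 and the one-dimensional Sobolev inequality, $\int_{|y|<1/2}(\ell+v^*)^2\lesssim\D$.

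If $\ell(y)<1$, there is a point $z\in\overline Z$ within distance $\ell(y)$ of $y+f_\lambda(y)e$. Since $a_i(z)\in K_i$ and $|a_i(z)-z|\le|v(z)|$, and $v$ is Lipschitz, we get $\dist(y+f_\lambda e,K_i)\lesssim\ell+v^*$. This bound is trivial if $\ell(y)\ge1$. By \eqref{position}, an outer unit normal $\nu$ of $K_i$ at $y+f_i(y)e$ has $\nu\cdot e\ge1/(2R)$. Hence $f_\lambda-f_i\le C(\ell+v^*)$ for $i=0,1$. Since $g\ge0$, also $|f_\lambda-f_i|\lesssim\ell+v^*$, and \eqref{L2} follows.

\emph{Step 3.} The function $\psi=\mathbf 1_{K_\lambda}-(1-\lambda)\mathbf 1_{K_0}-\lambda\mathbf 1_{K_1}$ is supported in the shell $\{1\le|z|\le R\}$, and $\int\psi\le\D$. Take a smooth partition of unity $\chi_j\ge0$ on this shell, with $\chi_j$ supported in a half-cylinder $\{y+te_j:y\perp e_j,\ |y|<1/2,\ t>0\}$. We may arrange that $e_1=e$ and that $\chi_1=1$ at the points of the shell with $|y|<1/4$, $t>0$. The number of the $\chi_j$ and their Lipschitz constants depend only on $k$ and $R$.

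Integrate along lines parallel to $e_j$, with $f_i$ and $g$ taken in that direction. By \eqref{L2},
\begin{align*}
\int\chi_j\psi&=\int_{|y|<1/2}\Big((1-\lambda)\int_{f_0}^{f_\lambda}\chi_j\,dt+\lambda\int_{f_1}^{f_\lambda}\chi_j\,dt\Big)dy\\
&\ge\int_{|y|<1/2}\chi_j(y+f_\lambda e_j)\,g\,dy-C\D .
\end{align*}
The last integral is non-negative for each $j$. Summing over $j$ proves the lemma.
\end{proof}

We use the lemma to extend the linear estimate of Proposition \ref{fht} to the convex hull of the sum. In the plane, a sharper estimate for this hull is a key step in \cite{HST}.

\begin{prop}\label{hull}
Let $S_0,S_1\subset\R^k$ be non-empty, bounded and open. Put $S_\lambda=(1-\lambda)S_0+\lambda S_1$ and $\D=|S_\lambda|-|S_0|^{1-\lambda}|S_1|^\lambda$. If $\D/|S_\lambda|$ is small enough in terms of $k$ and $\lambda$, then
$$
|\co S_i\setminus S_i|\lesssim\D,\qquad i=0,1,\lambda .
$$
By \eqref{lift}, the same holds in $\HH$ with the measure $\mu$.
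\end{prop}

\begin{proof}
Since $|S_\lambda|\ge\M_{1/k}(|S_0|,|S_1|)$, the three volumes are comparable and, by \eqref{means}, $(|S_0|-|S_1|)^2\lesssim\D|S_\lambda|$. The sets $S_i\times(0,1/|S_i|)$, $i=0,1$, have volume $1$. Their combination has volume $|S_\lambda|/\M_{-1}(|S_0|,|S_1|)\le1+C\D/|S_\lambda|$. Passing to these sets, we may assume that $k\ge2$, $|S_0|=|S_1|$ and $|S_\lambda|\le(1+\delta)|S_0|$ with $\delta>0$ small. In view of Proposition \ref{fht}, we have to show that $|\co S_\lambda\setminus S_\lambda|\lesssim\delta|S_0|$.

By Proposition \ref{fht}, translates of $S_0$ and $S_1$ each fill at least half of one convex set. By John's theorem, after a linear map both sets have diameter and volume $\approx1$. Choose smooth convex bodies $K_i\supset S_i$ with positive curvature, close to $\co S_i$, with $|K_i\setminus S_i|\lesssim\delta$. After translations and a common dilation, \eqref{position} holds with $R=R(k)$. Put $m=|K_\lambda\setminus S_\lambda|$. It suffices to prove $m\lesssim\delta$. Lemma \ref{gain} gives, in every direction $e$,
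\begin{equation}\label{gm}
\int_{|y|<1/4}g\,dy\lesssim|K_\lambda|-|S_0|\lesssim m+\delta .
\end{equation}

Fix $e$ and $\eps\in(0,1)$. For $p\in e^\perp$ let $F_i(p)=h_{K_i}(p+e)$, where $h$ is the support function. The boundary point $z_i$ of $K_i$ with outer normal $p+e$ projects to $DF_i(p)$, and $z_\lambda=(1-\lambda)z_0+\lambda z_1$. We take $y=DF_\lambda(p)$, $|y|<1/4$, as the variable. For $i=0,1$ the segment
$$
I_i(y)=(1-\eps)z_i+\eps\big(y+[f_i(y)-1,f_i(y)]\,e\big)
$$
has length $\eps$ and is contained in $K_i$. It projects to $y_i=D\big((1-\eps)F_i+\eps F_\lambda\big)(p)$. The Hessians of the $F_i$ are positive definite, so the map $y\mapsto y_i$ is injective, with Jacobian at least $\eps^{k-1}$. Consequently
\begin{equation}\label{fibres}
\int_{|y|<1/4}|I_i(y)\setminus S_i|\,dy\le\eps^{1-k}|K_i\setminus S_i|\lesssim\eps^{1-k}\delta .
\end{equation}

Let $I=(1-\lambda)I_0+\lambda I_1$. The one-dimensional Brunn-Minkowski inequality gives $|I\setminus S_\lambda|\le|I_0\setminus S_0|+|I_1\setminus S_1|$; this is trivial if some $I_i\cap S_i$ is empty. The segment $I$ is $y+[f_\lambda(y)-\eps,f_\lambda(y)]e$ lowered by $\eps g(y)$. By \eqref{gm} and \eqref{fibres}, the set
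$$
T_e=\{y+te:\ |y|<1/4,\ f_\lambda(y)-\eps\le t\le f_\lambda(y)\}
$$
therefore satisfies $|T_e\setminus S_\lambda|\lesssim\eps m+\eps^{1-k}\delta$.

Let $\kappa=\eps/(2R)$. As $e$ ranges in a $1/(5R)$-net of the sphere, the sets $T_e$ cover $K_\lambda\setminus(1-\kappa)K_\lambda$. Indeed, a point $z$ of this set has the form $y+te$ with $|y|<1/4$ and $t>0$, for some $e$ in the net. If $t<f_\lambda(y)-\eps$, then $z$ is a convex combination of $y+f_\lambda(y)e$ and $y\in\frac14K_\lambda$, with weight at least $\eps/R$ on $y$. This would give $z\in(1-\kappa)K_\lambda$.

On the other hand $(1-\kappa)K_\lambda\subset S_\lambda$ if $\delta$ is small in terms of $\eps$. Indeed, a point of this set is $(1-\lambda)x_0+\lambda x_1$ with $x_i+B_\kappa\subset K_i$, and for some $v\in B_\kappa$ we have both $x_0+\lambda v\in S_0$ and $x_1-(1-\lambda)v\in S_1$.

Thus $m\lesssim\eps m+\eps^{1-k}\delta$, and we conclude by fixing $\eps$ small.
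\end{proof}

\section{Convex sets}

In this section the weight is $1/2$ and all constants depend only on $n$. For convex sets $K_-\subset K_+$ we write
$$
K_m=\frac{K_-+K_+}2,\qquad X_\pm=X(K_\pm),\qquad X_m=X(K_m),\qquad v=\frac{|K_+\setminus K_-|}{|K_-|}.
$$

\subsection{A single path}
The exponent $2$ comes from the following lemma, which is uniform in $\omega$.

\begin{lem}\label{single}
If $K_-\subset K_+\subset2K_-$ are non-empty bounded open convex sets, then
$$
X_+-X_-\lesssim v\,X_-,\qquad v^2X_-\lesssim X_m-\sqrt{X_-X_+}\,.
$$
\end{lem}

\begin{proof}
We may pass to closures. Let $W=\co\omega([0,1])$ and, for $i\in\{-,+,m\}$, let $r_i=r(K_i,W)$ and $p_i=P_{K_i}^{1/(n-1)}$, extended by $0$ beyond $r_i$. By \eqref{inner},
$$
|K_i|=\int_0^\infty p_i^{n-1}\,ds,\qquad X_i=\int_0^\infty2s\,|K_i\ominus sW|\,ds=\int_0^\infty s^2p_i^{n-1}\,ds .
$$
The statement involves only quotients of such integrals. So we may rescale the variable $s$ and the values of the $p_i$ to get $r_-=p_-(0)=2$. By \S\ref{bodies}, $p_i$ is concave and non-increasing on $[0,r_i]$, and
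$$
(2-s)_+\le p_-\le p_+\le4,\qquad r_+\le4 .
$$
Thus $X_\pm\approx1$ and $v\approx\int(p_+^{n-1}-p_-^{n-1})$, and the first inequality is clear.

Put $\D=X_m-\sqrt{X_-X_+}$ and consider the origin-symmetric convex bodies
$$
Z_i=\{(y,\xi)\in\R^3\times\R^{n-1}:\ |y|\le r_i,\ \max_j|\xi_j|\le p_i(|y|)\}.
$$
We have $|Z_i|=2^{n+1}\pi X_i$ and $B_1\subset Z_\pm\subset B_{4\sqrt n}$. By the monotonicity and joint concavity in \S\ref{bodies}, $\frac12(Z_-+Z_+)\subset Z_m$. The Brunn-Minkowski inequality and \eqref{means} give
\begin{equation}\label{far}
\int_0^\infty s^2(p_+^{n-1}-p_-^{n-1})\,ds=X_+-X_-\lesssim\sqrt\D .
\end{equation}
Let $p_*(s)$ be the supremum of $\frac12(p_-(s')+p_+(s''))$ over $s'\in[0,r_-]$, $s''\in[0,r_+]$ with $s'+s''=2s$. Then $\frac12(Z_-+Z_+)$ is the body built in the same way from $p_*$. Lemma \ref{gain}, in the direction of the last coordinate, yields
\begin{equation}\label{near}
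\int_0^{1/8}s^2\Big(p_*-\frac{p_-+p_+}2\Big)ds\lesssim\D .
\end{equation}

For $q>0$ and $i\in\{-,+,*\}$ let $s_i(q)$ maximize $p_i(s)+qs$ on the interval where $p_i$ is concave. For a.e.\ $q$ these points are unique and $s_*=(s_-+s_+)/2$. Moreover
$$
p_i(s)=p_i(0)-\int_0^\infty(s-s_i(q))_+\,dq\qquad(0\le s<2),
$$
and $p_*(0)=(p_-(0)+p_+(0))/2$. Let $I_q$ be the part in $[0,1/8]$ of the interval with endpoints $s_-(q)$, $s_+(q)$, and let $\phi=p_+-p_-\ge0$. It follows that, a.e.\ on $[0,1/8]$,
$$
|\phi'(s)|\le\int_0^\infty\mathbf 1_{I_q}(s)\,dq,\qquad
p_*(s)-\frac{p_-(s)+p_+(s)}2\ge\frac12\int_0^\infty\dist(s,\R\setminus I_q)\,dq .
$$
By concavity $|p_\pm'|<3$ on $[0,1/4]$, so $I_q$ is empty for $q>3$. Every bounded interval $I\subset[0,\infty)$ satisfies $(\int_Is\,ds)^2\le32\int s^2\dist(s,\R\setminus I)\,ds$, as one sees by integrating over its right half. The Cauchy-Schwarz inequality in $q$ and \eqref{near} now give
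$$
\int_0^{1/8}s|\phi'|\,ds\le\int_0^3\!\!\int_{I_q}s\,ds\,dq\lesssim\sqrt\D .
$$

On $[0,1/8]$ we have $p_+^{n-1}-p_-^{n-1}\approx\phi$. By \eqref{far} there is $b\in[1/16,1/8]$ with $\phi(b)\lesssim\sqrt\D$, and hence
$$
\int_0^b\phi\,ds=b\phi(b)-\int_0^bs\phi'\,ds\lesssim\sqrt\D .
$$
The range $s\ge b$ is covered by \eqref{far}. So $v\lesssim\sqrt\D$.
\end{proof}

\subsection{Averaging over paths}

\begin{prop}\label{convex}
There are $\eps_0,\sigma_0\in(0,1)$, depending only on $n$, such that the following holds. Let $K_0,K_1$ be bounded open convex sets, $K_-=K_0\cap K_1$ and $K_+=\co(K_0\cup K_1)$. Assume $K_+\subset(1+\eps_0)K_-$ and $1/2\le\tau(K_-)\le2$. Let $\alpha=\|u_{K_0}-u_{K_1}\|_{L^1}$, and let $\beta\ge0$ satisfy
$$
\tau\Big(\frac{K_0+K_1}2\Big)\le\frac{\tau(K_0)+\tau(K_1)}2+\beta .
$$
Then $v\lesssim\sqrt\beta+\beta+\alpha$ and, for every $\sigma\in(0,\sigma_0]$,
\begin{equation}\label{variance}
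\mathcal V:=\E\,\frac{(X_+-X_-)^2}{X_-}\lesssim\sigma\beta+\sigma^{-5}(\alpha+\beta)^2 .
\end{equation}
\end{prop}

\begin{proof}
Write $u_i=u_{K_i}$, $\tau_i=\tau(K_i)$, and
$$
a=\tau_+-\tau_-\lesssim\eps_0,\qquad\Sigma=\tau_++\tau_--\tau_0-\tau_1,\qquad w=\min(u_0,u_1)-u_- .
$$

\emph{Step 1.} We have $\max(u_0,u_1)\in H^1_0(K_+)$ and $\min(u_0,u_1)\in H^1_0(K_-)$, and the values of $J$ at these two functions add up to $\tau_0+\tau_1$. So \eqref{energy} gives
\begin{equation}\label{Dw}
\int|Dw|^2\le2\Sigma .
\end{equation}
The support functions satisfy $h_{K_+}=\max(h_{K_0},h_{K_1})$ and $h_{K_-}\le\min(h_{K_0},h_{K_1})$. Hence $K_m\subset\frac12(K_0+K_1)$, and
\begin{equation}\label{taum}
\tau_m\le\frac{\tau_-+\tau_+}2-\frac\Sigma2+\beta .
\end{equation}
By Theorem \ref{borell} and \eqref{means}, $\tau_m\ge\frac12(\tau_-+\tau_+)-Ca^2$. Therefore
\begin{equation}\label{Sigma}
0\le\Sigma\lesssim\beta+a^2 .
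\end{equation}

\emph{Step 2.} We prove that
\begin{equation}\label{abound}
a\lesssim\sigma\sqrt\beta+\beta+\sigma^{-2}\alpha .
\end{equation}
Put $u=u_-$. Since $u_0+u_1=2\min(u_0,u_1)+|u_0-u_1|$ and $w\in H^1_0(K_-)$,
$$
a=\Sigma+\alpha+2\int w=\Sigma+\alpha+\int Dw\cdot Du .
$$
Let $r$ be the inradius of $K_-$. Choose a smooth $F$ with $F=0$ on $[0,\sigma^2r^2]$, $F'=1$ on $[2\sigma^2r^2,\infty)$, $0\le F'\le1$ and $|F''|\lesssim(\sigma r)^{-2}$. Then $F(u)\in C^\infty_c(K_-)$, and $|\Delta F(u)|\lesssim\sigma^{-2}$ by \eqref{convexbounds}. The function $h=u_0-u$ is harmonic in $K_-$ and $|w-h|\le|u_0-u_1|$. Thus
$$
\Big|\int Dw\cdot DF(u)\Big|=\Big|\int(w-h)\,\Delta F(u)\Big|\lesssim\sigma^{-2}\alpha .
$$
Again by \eqref{convexbounds},
$$
\int|D(u-F(u))|^2\le\int_{\{u<2\sigma^2r^2\}}|Du|^2=2\int\min(u,2\sigma^2r^2)\lesssim\sigma^2 .
$$
With \eqref{Dw} and \eqref{Sigma} we obtain
$$
a\lesssim\Sigma+\sigma\sqrt\Sigma+\sigma^{-2}\alpha\lesssim\beta+\sigma\sqrt\beta+(a+\sigma)a+\sigma^{-2}\alpha .
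$$
If $\eps_0$ and $\sigma_0$ are small, this gives \eqref{abound}.

\emph{Step 3.} The first inequality of Lemma \ref{single} and \eqref{repr} give $\mathcal V\lesssim va$. Take expectations in the second one. By \eqref{means} and \eqref{taum},
$$
v^2\lesssim\E\big(X_m-\sqrt{X_-X_+}\big)\le\tau_m-\frac{\tau_-+\tau_+}2+C\mathcal V\lesssim\beta+va .
$$
Hence $v\lesssim\sqrt\beta+a$, and $\mathcal V\lesssim(\sqrt\beta+a)a\lesssim\sigma\beta+a^2/\sigma$. Both claims now follow from \eqref{abound}, the first with $\sigma=\sigma_0$.
\end{proof}

\section{Convex hulls}

In this section $K$ is a bounded open convex set and $\Omega\subset K$ is open and non-empty.

\begin{lem}\label{paths}
For each $\omega$ let $C_\omega\subset\Gamma_\omega(K)$ be a convex set such that $\overline{C_\omega}\supset K\times\{0\}$ and $\mu(C_\omega)\ge\frac12X_\omega(K)$. Assume that $G=\{(x,s,\omega):(x,s)\in C_\omega\}$ is measurable. Then, with an absolute constant $C$,
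$$
\tau(K)-\tau(\Omega)\le C\,\E\,\mu\big(C_\omega\,\triangle\,\Gamma_\omega(\Omega)\big).
$$
\end{lem}

\begin{proof}
Let $\mathbf m=\mu\otimes\mathbb P$, and for an open set $U$ let $\mathbf\Gamma(U)=\{(x,s,\omega):(x,s)\in\Gamma_\omega(U)\}$. Put
$$
b=\tau(K)-\tau(\Omega)=\mathbf m(\mathbf\Gamma(K)\setminus\mathbf\Gamma(\Omega)),\qquad e=\mathbf m(G\,\triangle\,\mathbf\Gamma(\Omega)).
$$

\emph{Step 1: most paths in $K$ enter $G$ when contracted about any of their points.}
For $\theta,t\in[0,1]$ let
$$
\Phi^\theta_t(x,s)=\big(x+(1-\theta)s\,\omega(t),\ \theta s\big).
$$
This map contracts the path $x+s\omega$, with ratio $\theta$, about its point of parameter $t$. Let $C^\theta_\omega$ be the set of $(x,s)\in\HH$ with $\Phi_t^\theta(x,s)\in\overline{C_\omega}$ for all $t$, and let $G^\theta$ be the corresponding set of triples. Up to a null set, $C^\theta_\omega\subset\Gamma_\omega(K)$. For $\theta>0$ it agrees up to a null set with $\bigcap_{t\in\mathbb Q\cap[0,1]}(\Phi^\theta_t)^{-1}C_\omega$, which takes care of measurability.

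For $s',s''\ge0$ put
$$
f(s',s'')=\big|\{x:\ (x+s''\omega(t),s')\in\overline{C_\omega}\text{ for all }t\}\big| ,
$$
and let $f=0$ elsewhere. These are the volumes of the sections of a compact convex set, so $f$ is log-concave, and $f(0)=|K|$. We have
$$
I(\theta):=\mu(C_\omega^\theta)=\int_0^\infty2s\,f(\theta s,(1-\theta)s)\,ds,\qquad I(0)=X_\omega(K),\qquad I(1)=\mu(C_\omega).
$$
Write $I(1)=(1-\zeta)I(0)$, with $0\le\zeta\le1/2$. By Proposition \ref{ball} the function $I^{-1/2}$ is convex. Since $(1-\zeta)^{-1/2}\le1+\zeta$, we get $I(\theta)\ge(1+\theta\zeta)^{-2}I(0)\ge(1-2\theta\zeta)I(0)$. Taking expectations,
\begin{equation}\label{contract}
\mathbf m(\mathbf\Gamma(K)\setminus G^\theta)\le2\theta\,\mathbf m(\mathbf\Gamma(K)\setminus G)\le2\theta(b+e).
\end{equation}

\emph{Step 2: an occupation time.}
Fix an open set $\Omega'\Subset\Omega$, and put $E=K\setminus\Omega'$ and $u=u_K$. For $j\in\mathbb N$ let $v_j\in H^1_0(K)$ solve
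$$
-\tfrac12\Delta v_j+j\mathbf 1_Ev_j=1 .
$$
Then $0\le v_j\le u$ and $\frac12\int|Dv_j|^2+j\int_Ev_j^2=\int v_j$. The $v_j$ decrease to a function $v_\infty\in H^1_0(K)$ which vanishes a.e.\ outside $\Omega'$ and has $\frac12\int|Dv_\infty|^2\le\int v_\infty$. So $v_\infty\in H^1_0(\Omega)$ and $\int v_\infty\le J(v_\infty)\le\tau(\Omega)$. The numbers $b_j=\int(u-v_j)$ therefore satisfy $\lim b_j\ge b$.

Let $\nu=j\mathbf 1_Ev_j$, and let $\mathcal G$ be the Green operator of $-\frac12\Delta$ on $K$. Then $\mathcal G1=u$ and $\mathcal G\nu=u-v_j\le u$, so that $\int u\nu=b_j$. Let $\rho=\nu/u$ in $K$ and $\rho=0$ elsewhere, and define
$$
L(x,s,\omega)=s^2\int_0^1\rho(x+s\omega(t))\,dt .
$$
This is the integral of the bounded function $\rho$ along a Brownian path of duration $s^2$, and it vanishes on $\mathbf\Gamma(\Omega')$. Under $\mathbf m$ both the starting point and the duration have Lebesgue measure as their distribution. Split the path at one time, or at two. The Markov property and the symmetry of the Dirichlet heat kernel of $K$ give Kac's moment formulas
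\begin{equation}\label{kac}
\int_{\mathbf\Gamma(K)}L\,d\mathbf m=\int u\rho u=b_j,\qquad
\int_{\mathbf\Gamma(K)}L^2\,d\mathbf m=2\int u\rho\,\mathcal G(\rho u)\le2b_j .
\end{equation}

\emph{Step 3.} For fixed $t$ and $\omega$, the map $\Phi^\theta_t$ preserves $x+s\omega(t)$, multiplies $s$ by $\theta$ and has Jacobian $\theta$. Hence
$$
\int_{C_\omega}s^2\rho(x+s\omega(t))\,d\mu\ge\theta^4\int_{C^\theta_\omega}s^2\rho(x+s\omega(t))\,d\mu ,
$$
and so $\int_{G^\theta}L\le\theta^{-4}\int_GL$. By \eqref{contract}, \eqref{kac} and the Cauchy-Schwarz inequality,
$$
b_j\le\theta^{-4}\int_GL+\int_{\mathbf\Gamma(K)\setminus G^\theta}L
\le\sqrt{2b_j}\left(\theta^{-4}\sqrt{\mathbf m(G\setminus\mathbf\Gamma(\Omega'))}+\sqrt{2\theta(b+e)}\right).
$$
Take $\theta=1/16$, let $j\to\infty$, and then let $\Omega'\uparrow\Omega$. We find $\sqrt b\le2^{16}\sqrt{2e}+\frac12\sqrt{b+e}$, and the lemma follows.
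\end{proof}

The next lemma converts torsional rigidity into volume.

\begin{lem}\label{volume}
$\displaystyle\Big(\frac{|K\setminus\Omega|}{|K|}\Big)^2\lesssim\frac{\tau(K)-\tau(\Omega)}{\tau(K)}$.
\end{lem}

\begin{proof}
Put $E=K\setminus\Omega$, $u=u_K$ and $d=d_K$. Hardy's inequality $\int w^2/d^2\le4\int|Dw|^2$ holds for $w\in H^1_0(K)$, since $K$ is convex \cite{MMP}. With \eqref{energy} it gives
$$
\tau(K)-\tau(\Omega)=\frac12\int|D(u-u_\Omega)|^2\ge\frac18\int_E\frac{u^2}{d^2}.
$$
Let $r$ be the inradius of $K$, $0<\varrho<r$ and $K^\varrho=\{x\in K:d\ge\varrho\}$, and let $P$ denote perimeter. On $K^\varrho$ we have $u\ge d^2/n\ge\varrho d/n$.

Let $y\in\partial K^\varrho$ have a unique outer unit normal $\nu$. The ball $y+B_\varrho$ touches $\partial K$ in a direction which is normal to $K^\varrho$ at $y$, hence at $y+\varrho\nu$. Comparing $u$ with the torsion function of this ball, at $x=y+t\nu$, $0<t<\varrho$, we get $u\ge(\varrho^2-t^2)/n\ge\varrho d/n$. By the coarea formula these points $x$ fill a subset of $K\setminus K^\varrho$ of measure at least $\varrho P(K^\varrho)$, because the projection onto $K^\varrho$ is $1$-Lipschitz. Using \S\ref{bodies} with $W=B_1$, and $rP(K)\le n|K|$,
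$$
|\{x\in K:u<\varrho d/n\}|\le\varrho\big(P(K)-P(K^\varrho)\big)\le(n-1)\frac{\varrho^2}rP(K)\le\frac{n^2\varrho^2}{r^2}|K| .
$$
We may assume $|E|>0$ and choose $\varrho$ so that the last term equals $|E|/2$. Then
$$
\tau(K)-\tau(\Omega)\ge\frac{\varrho^2|E|}{16n^2}=\frac{r^2|E|^2}{32n^4|K|},
$$
and we conclude by \eqref{convexbounds}.
\end{proof}

\section{The main result}

\begin{proof}[Proof of Theorem \ref{main}]
By scaling, $\tau(\Omega_0)=\tau(\Omega_1)=1$. Let $\eps>0$ be small, to be fixed in Step 3, and let $\delta\le\eps$ be so small that Lemma \ref{rough} applies. Put
$$
K_i=\co\Omega_i\quad(i=0,1,\lambda),\qquad K_-=K_0\cap K_1,\qquad K_+=\co(K_0\cup K_1),
$$
and note that $K_\lambda=(1-\lambda)K_0+\lambda K_1$. These five sets and $\Omega_\lambda$ lie between $(1-\eps)Q$ and $Q$. Hence, for every $\omega$, the values of $X$ on them lie in
\begin{equation}\label{sandwich}
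[(1-N\eps)Y,\ Y],\qquad Y=X(Q).
\end{equation}
Since $1\le\tau(\Omega_\lambda)\le1+\eps$, their torsional rigidities are $1+O(\eps)$. In particular
$$
\eta:=\sum_{i=0,1,\lambda}\big(\tau(K_i)-\tau(\Omega_i)\big)\lesssim\eps .
$$
We want to prove $\eta\lesssim\delta$. Consider the random variables
\begin{align*}
D_1&=X(\Omega_\lambda)-(1-\lambda)X(\Omega_0)-\lambda X(\Omega_1),\\
D_0&=X(\Omega_\lambda)-X(\Omega_0)^{1-\lambda}X(\Omega_1)^\lambda,\\
\xi&=X(K_0)-X(\Omega_0)+X(K_1)-X(\Omega_1).
\end{align*}
By \eqref{repr}, $\E D_1\le\delta$ and $\E\xi\le\eta$. The variable $D_1$ may be negative, but $D_0\ge\max(D_1,0)$ by \eqref{super} and the Brunn-Minkowski inequality.

Call $\omega$ \emph{regular} if $\xi\le\sqrt\eps\,Y$. By \eqref{sandwich} we always have
$$
\min(\lambda,1-\lambda)\,\xi-N\eps Y\le D_1\le D_0\le\xi+N\eps Y .
$$
So, for small $\eps$,
\begin{equation}\label{irregular}
D_0\lesssim\sqrt\eps\,Y\quad\text{if $\omega$ is regular},\qquad D_0\approx D_1\approx\xi>\sqrt\eps\,Y\quad\text{otherwise}.
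\end{equation}

\emph{Step 1: $\eta\lesssim\E D_0$.}
Let $S_i=\Gamma(\Omega_i)$ for $i=0,1$, and $S_\lambda=(1-\lambda)S_0+\lambda S_1\subset\Gamma(\Omega_\lambda)$. For $i=0,1,\lambda$ define
$$
C^i_\omega=\co S_i\quad\text{if $\omega$ is regular},\qquad C^i_\omega=\Gamma(K_i)\quad\text{otherwise}.
$$
If $\omega$ is regular, each $S_i$ has measure at least $Y/2$, and
$$
\big(\mu(S_\lambda)-\mu(S_0)^{1-\lambda}\mu(S_1)^\lambda\big)+\mu(\Gamma(\Omega_\lambda)\setminus S_\lambda)=D_0,
$$
both terms being non-negative. By \eqref{irregular}, Proposition \ref{hull} applies and gives
$$
\mu\big(C^i_\omega\,\triangle\,\Gamma(\Omega_i)\big)\lesssim D_0 .
$$
If $\omega$ is not regular, the left-hand side is at most $\xi+N\eps Y$, and the same bound holds by \eqref{irregular}.

The sets $C^i_\omega$ satisfy the assumptions of Lemma \ref{paths} for the pair $\Omega_i\subset K_i$. They are measurable because $\{(x,s,\omega):(x,s)\in\co S_i\}$ is open for the uniform topology on paths, and regularity is a Borel condition. The lemma gives $\eta\lesssim\E D_0$.

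\emph{Step 2: $\E D_0\lesssim\delta+\mathcal V+\sqrt\eps\,\eta$}, with $\mathcal V$ as in \eqref{variance}.
We have $|X(\Omega_0)-X(\Omega_1)|\le X_+-X_-+\xi$. For regular $\omega$, \eqref{means} then gives
$$
D_0\le D_1+C\,\frac{(X_+-X_-)^2}{X_-}+C\sqrt\eps\,\xi .
$$
For the other $\omega$ we have $cD_0\le D_1$, with $0<c\le1$, by \eqref{irregular}. As $D_0\ge0$, the displayed inequality holds for all $\omega$ with $cD_0$ on the left. Now take expectations.

\emph{Step 3: proof of} (i).
By Theorem \ref{borell} the function $\tau((1-t)K_0+tK_1)^{1/N}-1$ is concave on $[0,1]$. It is non-negative, and at $t=\lambda$ it is at most $\delta+\eta$. Hence
\begin{equation}\label{allt}
\tau((1-t)K_0+tK_1)\le1+C(\delta+\eta)\qquad(0\le t\le1).
\end{equation}
For small $\eps$, Proposition \ref{convex} therefore applies with
\begin{equation}\label{alphabeta}
\beta\lesssim\delta+\eta,\qquad\alpha\le\|u_{\Omega_0}-u_{\Omega_1}\|_{L^1}+\eta\lesssim\sqrt\delta+\eta,
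\end{equation}
where we used \eqref{L1}. It gives $\mathcal V\lesssim\sigma\eta+\sigma^{-5}(\delta+\eta^2)$. By Steps 1 and 2 and $\eta\lesssim\eps$,
$$
\eta\lesssim\sigma^{-5}\delta+\big(\sigma+\sqrt\eps+\sigma^{-5}\eps\big)\eta .
$$
Fix first $\sigma$ and then $\eps$ so small that the last term is absorbed; this also fixes the threshold for $\delta$. We obtain $\eta\lesssim\delta$, which is (i).

\emph{Step 4: proof of} (ii).
By \eqref{alphabeta} and Proposition \ref{convex}, $|K_+\setminus K_-|\lesssim\sqrt\delta\,|K_-|$. By (i) and Lemma \ref{volume}, $|K_i\setminus\Omega_i|\lesssim\sqrt\delta\,|K_i|$ for $i=0,1$. This is (ii), with $K=K_+$.

\emph{Step 5: proof of} (iii).
The function $t\mapsto|(1-t)\widehat K_0+t\widehat K_1|$ is a polynomial of degree at most $N$. By the Brunn-Minkowski inequality, \eqref{hat} and \eqref{allt}, it lies between $\pi$ and $\pi(1+C\delta)$ on $[0,1]$. Its coefficients in the Bernstein basis are the mixed volumes of $\widehat K_0$ and $\widehat K_1$, so these are all $\pi+O(\delta)$. By \eqref{diskant}, each of the two bodies contains a homothetic copy of the other with ratio $1-C\delta^{1/N}$. Projecting on $\rn$ gives (iii).
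\end{proof}

\section{Proofs of Theorem \ref{thmA} and Theorem \ref{thmH}}

\begin{proof}
Let $\tau(\Omega_0)=\tau(\Omega_1)=1$ and $\tau(\Omega_\lambda)=1+\delta$. Since $A\le2$ and $H_0\le\tilde d$, we may assume that $\delta$ is small.

Let $K$ be as in Theorem \ref{main}(ii), with $0\in K$, and let $t^n=|\Omega_0|/|\Omega_1|$. Then $t=1+O(\sqrt\delta)$. The sets $\Omega_0$ and $t\Omega_1$ lie in $(1+C\sqrt\delta)K$ and have measure at least $(1-C\sqrt\delta)|K|$. Hence $A(\Omega_0,\Omega_1)\lesssim\sqrt\delta$.

Let $K_0',K_1'$ be the homothetic copies of $K_0,K_1$ with volume $1$ and centroid $0$. By Theorem \ref{main}(iii), $x+(1-\kappa)K_0'\subset K_1'$ for some $x$ and some $\kappa\lesssim\delta^{1/N}$. The set on the left has centroid $x$ and misses a volume at most $n\kappa$ of $K_1'$, so $|x|\lesssim\kappa\tilde d$. Thus $K_0'$ lies within distance $C\kappa\tilde d$ of $K_1'$. By symmetry, $H_0(K_0,K_1)\lesssim\tilde d\,\delta^{1/N}$.

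Finally, if the sets are convex, $\psi(\lambda)=\tau(\Omega_\lambda)^{1/N}-1$ is concave and vanishes at $0$ and $1$. Hence $\tau(\Omega_\lambda)-1\ge\psi(\lambda)\ge2\lambda(1-\lambda)\psi(1/2)$, and it is enough to use the case $\lambda=1/2$.
\end{proof}

\section{Some applications and examples}

\subsection{Minkowski's inequality and Minkowski's problem}
For a convex body $K$, let $T_K$ be the image under the Gauss map of the measure $\frac1{2N}|Du_K|^2\,d\mathcal H^{n-1}$ on $\partial K$. Colesanti and Fimiani \cite{CF} proved that
$$
\frac d{dt}\Big|_{t=0^+}\tau(K+tL)=N\int_{S^{n-1}}h_L\,dT_K
$$
for every convex body $L$, and that $T_K$ determines $K$ up to translation. Theorem \ref{thmA} gives a quantitative form of this uniqueness; for the surface area measure, compare \cite{BMR}.

\begin{cor}
Let $K,L$ be convex bodies with $\tau(K)=\tau(L)=1$. Then, with $c_n>0$ depending only on $n$,
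$$
\int_{S^{n-1}}h_L\,dT_K-1=\int_{S^{n-1}}h_L\,d(T_K-T_L)\ge c_n\,A(K,L)^2 .
$$
\end{cor}

\begin{proof}
By homogeneity $\int h_L\,dT_L=1$, and the derivative of $\tau((1-\lambda)K+\lambda L)$ at $\lambda=0$ is $N(\int h_L\,dT_K-1)$. Let $\lambda\to0$ in Theorem \ref{thmA}.
\end{proof}

\begin{oss}
Inserting Theorem \ref{thmA} in the argument of \cite[\S6]{GS} replaces $A^6$ by $A^2$ in the Urysohn inequality for torsional rigidity. There the extremal set is a ball, and this conclusion also follows from the sharp Saint-Venant inequality of \cite{BDV}. In Theorem \ref{borell} every convex set is extremal, and our constants are uniform over all of them.
\end{oss}

\subsection{Optimality}\label{examples}
Below $t>0$ is small.

\emph{Theorem \ref{thmA}.} Let $\Omega_0,\Omega_1$ be the congruent ellipsoids with semi-axes $(1+t,1,1,\dots,1)$ and $(1,1+t,1,\dots,1)$. Then $A\approx t$. The set $\Omega_\lambda$ lies in the ellipsoid whose squared semi-axes are the weighted means of those of $\Omega_0$ and $\Omega_1$. The torsional rigidity of an ellipsoid is a smooth function of its squared semi-axes, so $\delta\le C_n\lambda(1-\lambda)t^2$.

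For the next two examples, let $\Omega\subset K$ and let $\zeta$ be Lipschitz with $\zeta=1$ on $K\setminus\Omega$. Using $(1-\zeta)u_K$ in \eqref{energy}, we get
\begin{equation}\label{cutoff}
\tau(K)-\tau(\Omega)\le\frac12\int|D(\zeta u_K)|^2=\int\Big(\frac12u_K^2|D\zeta|^2+u_K\zeta^2\Big).
\end{equation}
We take $\zeta=\min\{1,(3-x_1/t)_+\}$.

\emph{Theorem \ref{main}, parts} (i) \emph{and} (ii). Let $K=\{2|x_2|<x_1<1\}\times(0,1)^{n-2}$ and $\Omega_0=\Omega_1=K\setminus\{t\le x_1\le2t\}$, so that $\Omega_\lambda\subset\co\Omega_0=K$. By comparison $u_K\le(x_1^2-4x_2^2)/3$. So \eqref{cutoff} gives
$$
\delta\le\frac{\tau(\co\Omega_0)}{\tau(\Omega_0)}-1\lesssim t^4,\qquad\text{while}\qquad|\co\Omega_0\setminus\Omega_0|\approx t^2 .
$$
Neither exponent can be improved, even for equal sets.

\emph{Theorem \ref{thmH} and Theorem \ref{main}}(iii). Let $K=\{(x_1,x'):2|x'|<x_1<1\}$ and $K'=K\cap\{x_1>t\}$. Now $u_K\le(x_1^2-4|x'|^2)/(4n-5)$, and \eqref{cutoff} gives $\tau(K)-\tau(K')\lesssim t^{n+2}$. Take $\Omega_0=K$ and $\Omega_1=\kappa K'$, where $\kappa=1+O(t^{n+2})$ makes the rigidities equal. Since $\Omega_\lambda\subset\kappa K$, we have $\delta\lesssim t^{n+2}$. The volumes of the two sets differ by $O(t^n)$, and their widths in the direction $x_1$ differ by about $t$. So $H_0\gtrsim t$.

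\subsection{The first eigenvalue}
The first Dirichlet eigenvalue $\Lambda$ satisfies a Brunn-Minkowski inequality \cite{BL}: if $\Lambda(\Omega_0)=\Lambda(\Omega_1)$, then $\Lambda(\Omega_\lambda)\le\Lambda(\Omega_0)$.

Let $K\subset\R^2$ be the circular sector with vertex $0$, radius $1$ and opening $\pi/q$, $q\ge2$, symmetric about the positive $x_1$-axis. Let $K'=K\cap\{x_1>t\}$. The first eigenfunction $\varphi$ of $K$ is $O(|x|^q)$. With the same $\zeta$, the test function $(1-\zeta)\varphi$ gives
$$
\Lambda(K')-\Lambda(K)\le C_q\int\varphi^2|D\zeta|^2\le C_q't^{2q}.
$$
Rescaling $K'$ as above, we obtain two convex sets with equal eigenvalues and deficit $O(t^{2q})$.

However $A(K,K')\ge c_qt^2$. Indeed, a homothety at distance $\varrho$ from the identity creates a symmetric difference of order at least $\min(\varrho,1)$ away from the vertex, and if $\varrho$ is much smaller than $t$, the vertex contributes an area of order $t^2$. Since $q$ is arbitrary, no fixed power of $A$ is controlled by the deficit of $\Lambda$, even for planar convex sets and with a constant depending on $\Omega_0$.

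\end{document}
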